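# A hyperbolic counterexample to the Eilenberg–Ganea conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group of cohomological dimension 2 and geometric dimension 3. It has a finite classifying space, and it can be chosen hyperbolic and virtually compact special. It then has a finite-index subgroup of geometric dimension 2. It also gives a torsion-free group with a relation gap and an aspherical counterexample to Wall's D(2) problem. The same method shows that the classical finitely presented candidates, built from a spine of the Poincaré sphere, are not counterexamples.

## 1. Introduction

Write $\operatorname{cd}G$ for the integral cohomological dimension of a group $G$, and $\operatorname{gd}G$ for the least dimension of a $K(G,1)$. By Eilenberg–Ganea [EG] and the Stallings–Swan theorem, these agree unless $\operatorname{cd}G=2$ and $\operatorname{gd}G=3$. The Eilenberg–Ganea conjecture says that this exception does not occur.

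### Previous results

- Bestvina and Brady [BB] found a finitely generated group, not finitely presented, that violates either this conjecture or Whitehead's asphericity conjecture. Brady, Leary and Nucinkis [BLN] disproved the analogue for proper actions of groups with torsion.
- In September 2026 OpenAI [O1] announced a *finitely generated*, residually finite counterexample.
- OpenAI [O2] gave a counterexample to Wall's D(2) problem. Bartholdi, Bridson, Mikhailov and Nicholson [BBMN] gave presentations with a relation gap. Ivanov [Iv] gave further examples of both kinds. All these groups have torsion, and the proofs use it.
- The standard *finitely presented* candidates are due to Bestvina [Be] and Davis [Da]. They are torsion-free finite-index subgroups of right-angled Coxeter groups with acyclic 2-dimensional nerve; see also [DL, LP].

To my knowledge, the conjecture has remained open for finitely presented groups.

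### New results

**Theorem A.** *There is a finite aspherical 3-complex $X$ whose fundamental group $G$ has $\operatorname{cd}G=2$ and has no 2-dimensional classifying space, finite or infinite.*

**Theorem B.** *The group $G$ can be chosen hyperbolic and virtually compact special, hence linear over $\mathbb Z$. For this choice, some finite-index subgroup of $G$ has a finite 2-dimensional classifying space.*

So Serre's theorem on finite-index subgroups of torsion-free groups fails for geometric dimension.

**Corollary C.** *The complex $X$ is an aspherical counterexample to the D(2) problem. The torsion-free group $G$ has a finite presentation whose relation module is free of some rank $r$, but whose relation subgroup is not the normal closure of $r$ elements.*

**Theorem D.** *Let $L$ be a finite flag 2-complex with $H^2(L;\mathbb Z)=0$, and let $W_L$ be its right-angled Coxeter group.*

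1. *Some finite-index subgroup of $W_L$ has a finite classifying space of dimension at most 2.*
2. *If $L$ subdivides a CW complex with at most eight 2-cells, then every torsion-free finite-index subgroup has one.*

Part 2 covers every flag subdivision of the 2-skeleton of the Poincaré dodecahedral space, which has six 2-cells.

### Method and credit

The starting point is Vylegzhanin's study of Cartesian subgroups of graph products [Vy], which follows an approach of Li Cai. He assembles a classifying space from cones, one at a time. By van Kampen's theorem, a cone costs one relation for each generator of the fundamental group of its base, whereas homology detects only the homology of the base.

We apply both sides of this comparison to the cone around a vertex. Cochains on its base can cancel *arbitrarily many* 3-dimensional pieces in cohomology (Lemma 2.1). Replacing the cone by well-chosen relations cancels *one* piece geometrically (Lemma 2.2). In Theorem D there are enough cones to cancel everything. In Theorem A many pieces share a cone, and they are indexed by loops in its base.

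The obstruction in Section 3 adapts the tower argument of [O2], which builds on Howie [Ho]. The perfect subgroup in Section 4 varies a device of [O2] and [BT]. Section 5 is in the spirit of Gromov's hyperbolization [DJ]. The proof of Theorem A uses only textbook results.

### Conventions

The letter $\rho$ denotes a rank-one complex local system, its monodromy character, and its pullbacks. Homology is computed with finite chains. If a 2-complex has $H_2(\,\cdot\,;\rho)=0$, then so does every subcomplex.

We use the following **gluing principle** [Ha, §1.B]. A graph of connected aspherical complexes with $\pi_1$-injective edge maps is aspherical. The part lying over any connected subgraph is $\pi_1$-injective.

## 2. Cancellation at cone points

A *filled complex* is a space $X=Z\cup M_1\cup\dots\cup M_k$ of the following kind.

- $Z$ is a finite connected simplicial 2-complex.
- Each *piece* $M_i$ is a compact connected oriented 3-manifold with nonempty triangulated boundary.
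- $M_i$ is attached by a simplicial map $\partial M_i\to Z$ that is injective on each simplex.

A *corner* of $M_i$ at a vertex $v$ of $Z$ is a vertex $c$ of $\partial M_i$ that maps to $v$. The link of $c$ in $\partial M_i$ maps to an oriented loop $\ell_c$ in the graph $\operatorname{Lk}(v,Z)$.

**Definition.** The order $M_1,\dots,M_k$ is *reducing* if for each $i$ there are a vertex $v_i$ (the *pivot*), a corner $c_i$ of $M_i$ at $v_i$, and an integral 1-cochain $\alpha_i$ on $\operatorname{Lk}(v_i,Z)$, such that

- $\alpha_i(\ell_{c_i})=\pm1$, and
- $\alpha_i(\ell_c)=0$ for every other corner $c$ at $v_i$ of any of $M_i,\dots,M_k$.

In the simplest case, $\operatorname{Lk}(v_i,Z)$ is a circle, $\ell_{c_i}$ goes once around it, and $M_i,\dots,M_k$ have no other corner at $v_i$. We then call the pivot *free*.

**Lemma 2.1.** *If $X$ has a reducing order, then $H^3(X;\mathcal A)=0$ for every $\mathbb Z\pi_1X$-module $\mathcal A$.*

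*Proof.* By the exact sequence of $(X,Z)$ and Lefschetz duality, $H^3(X;\mathcal A)$ is the cokernel of
$$\delta\colon H^2(Z;\mathcal A)\longrightarrow\bigoplus_j H^3(M_j,\partial M_j;\mathcal A)\cong\bigoplus_jH_0(M_j;\mathcal A).$$
Fix $i$ and an element $m$ of the fibre of $\mathcal A$ at $v_i$. Let $\beta$ be the 2-cocycle on $Z$ with value $\alpha_i(e)m$ on each triangle $v_i*e$, and value zero elsewhere.

The pullback of $\beta$ to $\partial M_j$ is supported on the stars of the corners $c$ at $v_i$. It is Poincaré dual to $\sum_c\alpha_i(\ell_c)\,m[c]$. So the $j$th component of $\delta\beta$ is zero for $j>i$, and is $\pm m[c_i]$ for $j=i$.

Since $M_i$ is connected, every element of $H_0(M_i;\mathcal A)$ has the form $m[c_i]$. By induction on $i$, the image of $\delta$ contains every summand. ∎

**Lemma 2.2.** *If $X$ has a reducing order with pairwise distinct pivots, then $X$ is homotopy equivalent to a finite 2-complex.*

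*Proof.* Choose disjoint small cone neighbourhoods $U_i$ of the pivots in $Z$. Identify the base of $U_i$ with $\operatorname{Lk}(v_i,Z)$. Add edges to this base to obtain a connected graph $\Lambda_i$, and extend $\alpha_i$ by zero.

The homomorphism $\alpha_i\colon\pi_1\Lambda_i\to\mathbb Z$ is onto. So $\pi_1\Lambda_i$ has a free basis on which $\alpha_i$ takes the values $1,0,\dots,0$. Attach 2-cells along all basis elements except the first. The result $D_i'$ is homotopy equivalent to a circle, and $\alpha_i$ identifies $\pi_1D_i'$ with $\mathbb Z$. Attach one more 2-cell along $\ell_{c_i}$. The result $D_i$ is contractible.

Replace each $U_i$ by $D_i$, obtaining $Z'\simeq Z$. The preimage of $U_i$ in $\partial M_j$ consists of one disc for each corner at $v_i$. As $D_i$ is contractible, we may map these discs to $D_i$ in any way that extends their boundary maps, without changing the homotopy type of $X$.

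Map the disc at $c_i$ by the characteristic map of the last 2-cell. Map the other such discs of $M_i,\dots,M_k$ into $D_i'$, which is possible because $\alpha_i$ vanishes on their boundaries. Let $\Delta_i$ be a small open disc in the last 2-cell. Its preimage in $\partial M_i\sqcup\dots\sqcup\partial M_k$ is a single disc in $\partial M_i$, mapped homeomorphically.

Put
$$V_i=\bigl(Z'\setminus(\Delta_1\cup\dots\cup\Delta_{i-1})\bigr)\cup M_i\cup\dots\cup M_k.$$
Then $V_1\simeq X$, and $V_{k+1}$ is a finite 2-complex. The space $V_i$ is obtained from $V_{i+1}$ by attaching $M_i$ along $\partial M_i\setminus\Delta_i$. Triangulate $M_i$ and collapse all its tetrahedra, starting from $\Delta_i$. This shows that, up to homotopy, $V_i$ is obtained from $V_{i+1}$ by attaching finitely many cells of dimension at most 2. Downward induction finishes the proof. ∎

**Lemma 2.3.** *Suppose that $X$ has a reducing order, that $\pi_1X$ is residually finite, and that every $\pi_1M_i$ has infinite image in $\pi_1X$. Then some finite cover of $X$ is homotopy equivalent to a finite 2-complex.*

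*Proof.* Choose a finite regular cover in which every piece over $M_i$ has degree at least $k$, for all $i$. Order the pieces of the cover by the index $i$, breaking ties arbitrarily. This order is reducing, and a piece over $M_i$ may use any lift of $c_i$ that it contains.

Each piece contains at least $k$ such lifts. At each vertex of the cover there are at most $k$ lifts of $c_1,\dots,c_k$ altogether. By Hall's marriage theorem the pivots can be chosen distinct. Apply Lemma 2.2. ∎

## 3. An obstruction to being 2-dimensional

**Lemma 3.1.** *Let $Y$ be a CW complex of dimension at most 2, possibly infinite, with $H_2(Y;\rho)=0$. Let $C$ be a closed connected oriented surface of genus $g\ge1$, and let $f\colon C\to Y$ be a map with $f^*\rho$ trivial. Then $f_*\colon H_1(C;\mathbb C)\to H_1(Y;\rho)$ is not injective.*

*Proof.* We may assume that $Y$ and $f$ are simplicial [Ha, Theorems 2C.1 and 2C.5]. Fix the triangulation of $C$.

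Consider simplicial factorizations $C\xrightarrow{f'}Y'\to Y$ of $f$ in which $f'$ is onto and $H_2(Y';\rho)=0$. The image of $f$ gives one. Since $Y'$ has at most as many vertices as $C$, we can choose one with the largest number of vertices.

We claim that $f'^*\colon H^1(Y';\mathbb Z)\to H^1(C;\mathbb Z)$ is injective. Otherwise $f'$ lifts to a connected infinite cyclic cover $\widehat Y\to Y'$. The second boundary map of $C_*(\widehat Y;\rho)$ is a matrix over $\mathbb C[t^{\pm1}]$. At $t=1$ it becomes the second boundary map of $C_*(Y';\rho)$, which is injective. So it has full column rank, and $H_2(\widehat Y;\rho)=0$.

The image $Y''$ of the lift therefore gives another factorization. By maximality, the surjection $Y''\to Y'$ is bijective on vertices, so it is an isomorphism. Then $\widehat Y\to Y'$ has a section, which is impossible. This proves the claim.

In particular $b_1(Y')\le2g$, so $\chi(Y')\ge1-2g$. Now suppose that $f_*$ is injective. Then so is $f'_*\colon H_1(C;\mathbb C)\to H_1(Y';\rho)$.

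If $\rho$ is nontrivial on $Y'$, then $H_0(Y';\rho)=0$. Hence $\chi(Y')=-\dim H_1(Y';\rho)\le-2g$, a contradiction.

If $\rho$ is trivial on $Y'$, then $H^1(Y';\mathbb C)\to H^1(C;\mathbb C)$ is onto. The cup product on $H^1(C;\mathbb C)$ is nonzero, so $H^2(Y';\mathbb C)\neq0$. This contradicts $H_2(Y';\rho)=0$. ∎

## 4. A model that need not be aspherical

From now on, $C$ is a closed oriented surface of genus 6.

**Proposition 4.1.** *There is a filled complex $X_0$, with underlying 2-complex $Z_0$, and a local system $\rho$ on $X_0$, such that:*

1. *the pieces are 3-balls, attached along embedded spheres $S_1,\dots,S_k\subset Z_0$, in a reducing order;*
2. *$H_2(X_0;\rho)=0$;*
3. *$C$ is a full subcomplex of $Z_0$, the system $\rho$ is trivial on $C$, and $H_1(C;\mathbb C)\to H_1(X_0;\rho)$ is injective.*

*Proof.* **Step 1: a presentation.** Let $\Gamma$ have generators $z,x,y,s$ and $t_{ij}$, for $1\le i\le6$ and $1\le j\le4$. Write $u_{ij}=t_{ij}z^3t_{ij}^{-1}$. The relations are
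$$xz^2x^{-1}=z^8,\qquad yz^3y^{-1}=z^9,\qquad sz^3s^{-1}=y,\qquad u_{i1}u_{i2}u_{i3}u_{i4}=1\quad(1\le i\le 6).$$
Let $Y$ be the presentation complex. Put $\zeta=e^{\pi\sqrt{-1}/3}$. Define $\rho(z)=\zeta$ and $\rho(y)=-1$, and let $\rho=1$ on the other generators. This respects the relations.

Evaluate at $\rho$ the Fox derivatives of the nine relators with respect to $x,y,s,t_{11},\dots,t_{61}$. The resulting matrix is triangular, with diagonal $1-\zeta^2,2,\dots,2$. Hence $H_2(Y;\rho)=0$.

**Step 2: a perfect subgroup.** Let $R$ be the normal closure of $w=z^6$ in $\Gamma$. The relations give
$$xwx^{-1}=w^4,\qquad ywy^{-1}=w^3,\qquad y^2=sws^{-1}\in R.$$
The $\mathbb Z\Gamma$-module $R/[R,R]$ is generated by $[w]$. Since $y^2$ acts trivially on it, $9[w]=[w]$. Therefore $x^2[w]=16[w]=0$, so $[w]=0$. Thus $R=[R,R]$.

Attach a disc $D$ to $Y$ along $w$, obtaining $Y_1$. The system $\rho$ extends to $Y_1$. Since $1+\zeta+\dots+\zeta^5=0$, the cell $D$ is a twisted cycle. By Step 1 it spans $H_2(Y_1;\rho)$.

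**Step 3: the surface.** In $\pi_1Y_1=\Gamma/R$ we have $u_{ij}^2=1$. So $u_{i1}u_{i2}u_{i3}=u_{i4}^{-1}$ has square 1, as does its conjugate $u_{i2}u_{i3}u_{i1}$. Thus $u_{i2}u_{i3}u_{i1}=u_{i1}u_{i3}u_{i2}$. It follows that
$$g_i=u_{i1}u_{i2}\quad\text{and}\quad h_i=u_{i2}u_{i3}$$
commute. Let $\phi\colon C\to Y_1$ send the standard generators of $\pi_1C$ to $g_1,h_1,\dots,g_6,h_6$. Then $\phi^*\rho$ is trivial.

Let $\mathbb C^{12}$ have basis $e_1,e_1',\dots,e_6,e_6'$. Let $z,x,y,s$ act on it by the scalars given by $\rho$. Let $t_{i1},\dots,t_{i4}$ act as the translations by $0,\ e_i,\ e_i+e_i',\ e_i'$. Then $u_{i1},\dots,u_{i4}$ are the point reflections in the vertices of a parallelogram, so their product is 1. We obtain an affine action of $\Gamma/R$ with linear part $\rho$.

The translation part of this action is a cocycle, and it defines a linear map $H_1(Y_1;\rho)\to\mathbb C^{12}$. This map sends $g_i$ to $-2e_i$ and $h_i$ to $-2e_i'$. Hence $\phi_*\colon H_1(C;\mathbb C)\to H_1(Y_1;\rho)$ is injective.

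**Step 4: killing $D$ with a cone.** Since $w\in[R,R]$, there is a map $\Sigma\to Y$ from a compact oriented surface with one boundary circle, which sends the boundary to $w$ and sends $\pi_1\Sigma$ into $R$. Put $\widehat\Sigma=\Sigma\cup D$.

Form $K$ by attaching discs, called *caps*, to $\widehat\Sigma$ along a standard symplectic system of curves in $\Sigma$. These curves are null-homotopic in $Y_1$, so $\widehat\Sigma\to Y_1$ extends to $\psi\colon K\to Y_1$. The complex $K$ is simply connected, and $H_2(K;\mathbb Z)=\mathbb Z[\widehat\Sigma]$. Consequently:

$(*)$ An integral 2-cochain on $K$ that vanishes on $[\widehat\Sigma]$ is a coboundary.

Triangulate $(Y_1,Y)$ and $D$ so that the characteristic map of $D$ is simplicial. By relative simplicial approximation, make $\psi$ simplicial, keeping it fixed on $D$ and keeping $\psi(\Sigma)\subset Y$. Make $\phi$ simplicial too. Fix a triangle $\tau_0\subset D$. No other triangle of $\widehat\Sigma$ maps onto the triangle $\psi(\tau_0)$.

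Let $X_0$ be the union along $Y_1$ of the mapping cylinder of $\phi$ and the mapping cone of $\psi$. Call the cone point $o$, and identify $C$ with the free end of the cylinder.

The groups $H_*(X_0,Y_1;\rho)\cong\widetilde H_{*-1}(K;\mathbb C)$ are concentrated in degree 3. The boundary of the generator is $\psi_*[\widehat\Sigma]$, which has a nonzero coefficient on $D$. So $H_2(X_0;\rho)=0$ and $H_1(X_0;\rho)=H_1(Y_1;\rho)$.

**Step 5: the order.** The natural cell structure of $X_0$ has one 3-cell for each triangle of $C$ or $K$. It is regular: each closed cell is a simplex or prism in which at most one face has been collapsed linearly onto a smaller simplex, and is therefore a ball. Let $Z_0$ be the barycentric subdivision of the 2-skeleton. Then $C$ is full in $Z_0$.

The link of $o$ in $Z_0$ is a subdivision of $K^{(1)}$. The corner loops at $o$ are the boundaries of the triangles of $K$. Write $\tau^*$ for the cochain dual to a triangle $\tau$. Order the 3-cells as follows.

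- First take the cells over triangles of $C$. The barycentres of these triangles are free pivots.
- Next take the cells over triangles $\tau$ of the caps. By $(*)$, $\tau^*=\delta\alpha$ for some $\alpha$, so $o$ is a pivot.
- Next take the cell over $\tau_0$. The barycentre of $\psi(\tau_0)$ is a free pivot.
- Last take the cells over the other triangles $\tau$ of $\widehat\Sigma$. With coherent orientations, $(*)$ gives $\tau^*-\tau_0^*=\delta\alpha$ for some $\alpha$, so $o$ is a pivot.

This order is reducing. ∎

## 5. The aspherical complex

Triangulate the torus as the $3\times3$ grid with diagonals, with vertex set $(\mathbb Z/3)^2$. Let $T$ be the complement of the open triangle with vertices $(0,0),(1,0),(1,1)$. The row and the column through $(2,2)$ are curves $a,b$ in the interior of $T$. Each has three edges, and together they form a basis of $H_1(T;\mathbb Z)$.

To *handle* a triangle $\tau$ of a simplicial 2-complex is to replace it by a copy $T_\tau$ of $T$ with the same boundary. We call the copies of $a$ and $b$ its *handle curves*. Handling only subdivides the links of old vertices. The link of each new vertex is a circle.

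### 5.1. Handles and cones

Form $Z_1$ from $Z_0$ by handling every triangle not in $C$. Each sphere $S_i$ becomes a closed oriented surface $S_i'$. The handle curves in $S_i'$ form a basis of $H_1(S_i';\mathbb Z)$. Put
$$X_1=Z_1\cup\bigcup_{i=1}^k(o_i*S_i'),$$
where the $o_i$ are new cone points. This is a simplicial 3-complex. Maps $T_\tau\to\tau$ that fix the boundary give a map $Z_1\to Z_0$, which extends to $X_1\to X_0$. Pull back $\rho$ along it.

Let $\gamma$ be a handle curve of $Z_1$ that lies in at least one $S_i'$, and let $i(\gamma)$ be the least such $i$. For each $j>i(\gamma)$ with $\gamma\subset S_j'$, put
$$O_{\gamma,j}=(o_{i(\gamma)}*\gamma)\cup(o_j*\gamma).$$
This is a 2-sphere with six triangles.

**Lemma 5.1.** *The map $H_1(C;\mathbb C)\to H_1(X_1;\rho)$ is injective, and the map $H_2(C;\mathbb C)\to H_2(X_1;\rho)$ is zero. The spheres $O_{\gamma,j}$ span $H_2(X_1;\rho)$.*

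*Proof.* The first assertion follows by mapping to $X_0$.

Up to homotopy, handling adds two loops and multiplies the attaching word of a 2-cell by their commutator. Since $\rho$ is trivial on these loops, the twisted boundary of the cell is unchanged. Thus $H_2(Z_1;\rho)\cong H_2(Z_0;\rho)$, and the handle curves are linearly independent in $H_1(Z_1;\rho)$.

The system $\rho$ is trivial on each $S_i'$. The sequence of the pair $(X_1,Z_1)$ reads
$$\bigoplus_iH_2(S_i';\mathbb C)\to H_2(Z_1;\rho)\to H_2(X_1;\rho)\to\bigoplus_iH_1(S_i';\mathbb C)\to H_1(Z_1;\rho).$$
The first map is onto because $H_2(X_0;\rho)=0$. So the second map is zero, which proves the second assertion.

It also follows that $H_2(X_1;\rho)$ is the kernel of the last map. This kernel is spanned by differences of two copies of the same handle curve, and these are the images of the spheres $O_{\gamma,j}$. ∎

### 5.2. Replacing the cones

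Fix compact connected oriented aspherical 3-manifolds $B$ and $E$, with $\pi_1$-injective boundary components, such that:

- $\partial B$ is connected of genus 3, and $H_2(B;\mathbb Q)=0$;
- $\partial E$ has two components of genus 6, and the inclusion of each in $E$ is a rational homology isomorphism.

For Theorem A one can take $E=C\times[0,1]$, and take for $B$ the orientable interval bundle over the closed nonorientable surface of Euler characteristic $-2$.

Form $Z_2$ from the 2-skeleton of $X_1$ by handling every triangle that contains some $o_i$. Then $Z_1\subset Z_2$, and two families of embedded oriented surfaces appear in $Z_2$.

- The boundary of each tetrahedron of $X_1$ becomes a surface $Q$ of genus 3.
- Each sphere $O_{\gamma,j}$ becomes a surface $F_{\gamma,j}$ of genus 6. Let $\mathcal F$ be the set of these surfaces.

Each newly handled triangle lies in exactly two tetrahedra of $X_1$, because $S_i'$ is a closed surface. Assign its curve $a$ to one of them and its curve $b$ to the other. Each $Q$ receives three disjoint curves, which span a Lagrangian summand of $H_1(Q;\mathbb Z)$.

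By duality, the kernel of $H_1(\partial B;\mathbb Z)\to H_1(B;\mathbb Q)$ is also a Lagrangian summand. The group $\mathrm{Sp}_6(\mathbb Z)$ is transitive on such summands, and its elements are realized by homeomorphisms. So we can attach a copy $B_Q$ of $B$ along each $Q$ in such a way that the three assigned curves span the kernel of $H_1(Q;\mathbb Q)\to H_1(B_Q;\mathbb Q)$. Put
$$P=Z_2\cup\bigcup_QB_Q.$$

Collapse the new handles, and map each $B_Q$ into its tetrahedron. This gives a map $p\colon P\to X_1$ that is the identity on $Z_1$. Pull back $\rho$ along $p$.

**Lemma 5.2.**

1. *$H_1(C;\mathbb C)\to H_1(P;\rho)$ is injective.*
2. *$H_2(C;\mathbb C)\to H_2(P;\rho)$ is zero.*
3. *The system $\rho$ is trivial on each $F\in\mathcal F$, and the fundamental classes of these surfaces span $H_2(P;\rho)$.*

*Proof.* Let $W_i\subset Z_2$ be the handled 2-skeleton of $o_i*S_i'$. Let $P_i$ be the union of $W_i$ with the pieces $B_Q$ belonging to this cone. We show that $P_i$ is acyclic over $\mathbb Q$.

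The 2-skeleton of the cone is simply connected, and the boundaries of the tetrahedra form a basis of its $H_2$. So the surfaces $Q$ form a basis of $H_2(W_i)$, and the new handle curves form a basis of $H_1(W_i)$.

Also $H_*(P_i,W_i)=\bigoplus_QH_*(B_Q,Q)$. Each summand vanishes in degrees 0 and 1, since $H_1(B_Q,Q)\cong H^2(B_Q)=0$. In degree 2 it maps isomorphically onto the span of the curves assigned to $Q$. In degree 3 it maps isomorphically onto the span of $[Q]$. Every new handle curve was assigned exactly once. Hence $H_{n+1}(P_i,W_i)\to\widetilde H_n(W_i)$ is an isomorphism for every $n$, and $P_i$ is acyclic over $\mathbb Q$.

The system $\rho$ is trivial on $P_i$ and on $o_i*S_i'$. By excision, $p$ induces an isomorphism $H_*(P,Z_1;\rho)\to H_*(X_1,Z_1;\rho)$. It therefore induces an isomorphism $H_*(P;\rho)\to H_*(X_1;\rho)$. Finally, $p$ maps $F_{\gamma,j}$ to the sphere $O_{\gamma,j}$ with degree one. Apply Lemma 5.1. ∎

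### 5.3. The group

For each $F\in\mathcal F$, take a copy $E_F$ of $E$. Identify one of its boundary components with $F$ and the other with $C$. Define
$$X=P\cup\bigcup_{F\in\mathcal F}E_F,\qquad G=\pi_1X.$$
Thus $X$ is a filled complex with underlying 2-complex $Z_2$ and pieces $B_Q$ and $E_F$.

**Lemma 5.3.** *The spaces $Z_2$, $P$ and $X$ are aspherical. The surface $C$ and all the surfaces $Q$ and $F$ are $\pi_1$-injective in each of them.*

*Proof.* The complex $C\cup Z_0^{(1)}$ is homotopy equivalent to a wedge of $C$ and circles. Since $C$ is full, the boundary of a triangle not in $C$ passes exactly once over some edge outside $C$. So it has infinite order in $\pi_1(C\cup Z_0^{(1)})$. By the gluing principle, $Z_1$ is aspherical, and $C$ and each $T_\tau$ are $\pi_1$-injective in it. In particular, the handle curves have infinite order in $\pi_1Z_1$.

We obtain $Z_2$ from $Z_1$ by adding the edges at the $o_i$, and then attaching copies of $T$. Each attaching loop passes exactly once over some new edge. As before, $Z_2$ is aspherical, and $Z_1$ and the new copies of $T$ are $\pi_1$-injective in it.

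Let $A$ be one of the surfaces $Q$ or $F_{\gamma,j}$. In the first case, $A\cap Z_1$ is a triangle. In the second it is the circle $\gamma$, which has infinite order in $\pi_1Z_1$ and cuts $A$ into two surfaces of genus 3. In both cases $A$ is $\pi_1$-injective in $Z_1\cup A$.

We obtain $Z_2$ from $Z_1\cup A$ by adding the remaining edges and copies of $T$. The attaching loops have infinite order, since they do in $\pi_1Z_2$. So $A$ is $\pi_1$-injective in $Z_2$.

The assertions about $P$ and $X$ now follow from the gluing principle. ∎

**Lemma 5.4.** *The pieces of $X$ have a reducing order.*

*Proof.* **First take all the pieces $E_F$.** For $F=F_{\gamma,j}$ use the pivot $o_j$. Its link in $Z_2$ is a subdivision of the 1-skeleton of $S_j'$. Since $o_j\notin C$, the corner loops at $o_j$ are of two kinds:

- boundaries of triangles of $S_j'$, which come from the pieces $B_Q$;
- handle curves of $S_j'$, which come from members of $\mathcal F$.

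Since $j\ne i(\gamma)$, the curve $\gamma$ occurs exactly once in this list, namely for $F_{\gamma,j}$. The handle curves are a basis of $H_1(S_j';\mathbb Z)$. So some integral 1-cocycle on $S_j'$ takes the value 1 on $\gamma$ and 0 on all the other handle curves. Being a cocycle, it also vanishes on boundaries of triangles. This is the required cochain.

**Then take the pieces $B_Q$, cone by cone,** in the order $i=1,\dots,k$ of Proposition 4.1. The pieces of the $i$th cone correspond to the triangles of $S_i'$. Let $v_i$ and $\alpha_i$ be the pivot and cochain used for $S_i$ in $X_0$. Order the triangles of $S_i'$ so that the first contains $v_i$, and each later one shares an edge with an earlier one.

For the first triangle use the pivot $v_i$. The graph $\operatorname{Lk}(v_i,Z_1)$ subdivides $\operatorname{Lk}(v_i,Z_0)$, so we can transfer $\alpha_i$ to it. The complex $\operatorname{Lk}(v_i,X_1)$ is obtained from this graph by coning off the circle $\ell_j=\operatorname{Lk}(v_i,S_j')$ for each $j$ with $v_i\in S_j'$. Its 1-skeleton, subdivided, is $\operatorname{Lk}(v_i,Z_2)$. The boundaries of its triangles are exactly the corner loops at $v_i$ of the pieces $B_Q$.

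Extend $\alpha_i$ over the radial edges of the cone on each $\ell_j$, one edge at a time. We can make it vanish on the boundaries of all triangles of that cone except one prescribed triangle, where its value is $\pm\alpha_i(\ell_j)$. This value is $0$ for $j>i$ and $\pm1$ for $j=i$. Taking the prescribed triangle for $j=i$ to be the one that corresponds to our piece gives the required cochain.

For a later triangle, let $e$ be an edge that it shares with an earlier one. Take an interior vertex of $T_{o_i*e}$. The corners there belong to the two corresponding pieces $B_Q$, and possibly to some pieces $E_F$. All of these except the current piece come earlier. So this vertex is a free pivot. ∎

## 6. Proof of Theorem A

By Lemmas 5.3, 5.4 and 2.1, $X$ is a finite 3-dimensional $K(G,1)$, and $H^3(G;\mathcal A)=0$ for every $\mathbb ZG$-module $\mathcal A$. So $\operatorname{cd}G\le2$. Equality holds because $G$ contains $\pi_1C$.

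It remains to exclude a 2-dimensional classifying space. We do this by finding a subgroup that violates Lemma 3.1.

Collapse $P$ to a point and each $E_F$ to a loop. This maps $G$ onto the free group on $\mathcal F$. The corresponding cover of $X$ is a tree of copies $P_w$ of $P$, indexed by the elements $w$ of the free group. A copy of $E_F$ joins $F\subset P_w$ to $C\subset P_{wF}$.

Let $N$ be the part of this cover lying over the subtree of positive words, including the empty word $\varnothing$. By the gluing principle, $N$ is aspherical and $\pi_1N$ is a subgroup of $G$. The systems $\rho$ on the $P_w$ are trivial on $C$ and on each $F$. So they extend to a system $\rho$ on $N$ that is trivial on each copy of $E$.

**Claim.** *We have $H_2(N;\rho)=0$. For $C\subset P_\varnothing$, the map $H_1(C;\mathbb C)\to H_1(N;\rho)$ is injective.*

Let $P^+=E\cup_CP$, and let $C^+$ be the other boundary component of $E$. Both ends of $E$ include as rational homology isomorphisms. So Lemma 5.2(1) and (2) give:
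$$H_1(C^+;\mathbb C)\to H_1(P^+;\rho)\text{ is injective},\qquad H_2(C^+;\mathbb C)\to H_2(P^+;\rho)\text{ is zero}.\tag{†}$$

We build $N$ from $P_\varnothing$ by attaching such spaces $P^+$ one at a time, in order of word length. Each step has the form $V'=V\cup_{C^+}P^+$. With coefficients in $\rho$, the Mayer–Vietoris sequence is
$$H_2(V)\oplus H_2(P^+)\to H_2(V')\to H_1(C^+)\to H_1(V)\oplus H_1(P^+)\to H_1(V').$$
By the first half of (†), the first map is onto and $H_1(V)\to H_1(V')$ is injective.

Pass to the direct limit. Together with Lemma 5.2(1), this proves the assertion about $H_1$. It also shows that $H_2(N;\rho)$ is spanned by the images of the groups $H_2(P_w;\rho)$. By Lemma 5.2(3), it is therefore spanned by the surfaces $F\subset P_w$. Each such surface is the surface $C^+$ of $E_F\cup P_{wF}$. Its class vanishes by the second half of (†). This proves the claim.

Suppose that $G$ had a classifying space of dimension at most 2. Its cover $Y$ corresponding to $\pi_1N$ would be a 2-complex homotopy equivalent to $N$. By the claim, the map $C\to N\simeq Y$ would contradict Lemma 3.1. Hence $\operatorname{gd}G=3$. ∎

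## 7. Proofs of Theorem B and Corollary C

We use three published results.

**(M)** (Myers [My].) A compact oriented 3-manifold with nonempty boundary, all of whose boundary components have genus at least 2, is homology cobordant relative to its boundary to a compact hyperbolic 3-manifold with totally geodesic boundary.

**(K)** (Bestvina–Feighn [BF], Kapovich [Ka].) Consider a finite graph of hyperbolic groups whose edge maps are quasi-isometric embeddings. Suppose it is acylindrical, meaning that all sufficiently long segments of its Bass–Serre tree have trivial pointwise stabilizer. Then its fundamental group is hyperbolic, and the vertex groups are quasiconvex in it.

**(W)** (Wise [Wi]; see also [Ag, §10].) A hyperbolic group that splits as a finite graph of virtually compact special groups, with quasiconvex edge groups, is virtually compact special. Fundamental groups of compact hyperbolic 3-manifolds with totally geodesic boundary are virtually compact special.

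Free groups and closed hyperbolic surface groups are also virtually compact special. Such groups are linear over $\mathbb Z$, hence residually finite [HW].

*Proof of Theorem B.* Homology cobordism relative to the boundary preserves the homological conditions on $B$ and $E$ in Section 5.2. By (M), we may therefore choose both manifolds hyperbolic with totally geodesic boundary. They are then aspherical, and their boundary groups inject and are quasiconvex. Two distinct boundary planes in the universal cover have a unique common perpendicular, so their stabilizers intersect trivially.

Consider the gluings used in the proof of Lemma 5.3 to build $Z_2$, starting from $C$ or passing through $Z_1\cup A$. On fundamental groups, each is a free product or an amalgam over an infinite cyclic subgroup. In the latter case the subgroup is malnormal in one factor: it is generated by $\partial T$ in $\pi_1T$, or by the simple closed curve $\gamma$ in $\pi_1F_{\gamma,j}$. So each splitting is acylindrical.

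Repeated use of (K) and (W) shows that $\pi_1Z_2$ is hyperbolic and virtually compact special. It also shows that the subgroups $\pi_1C$, $\pi_1Q$ and $\pi_1F$ are quasiconvex in it.

The group $G$ splits as a bipartite graph of groups. One side consists of $\pi_1Z_2$, and the other of the groups $\pi_1B_Q$ and $\pi_1E_F$. Two distinct edges at a 3-manifold vertex of the Bass–Serre tree have trivial common stabilizer. So the splitting is acylindrical. By (K) and (W), $G$ is hyperbolic and virtually compact special.

In particular, $G$ is residually finite. Each piece of $X$ has an infinite fundamental group that injects into $G$. By Lemmas 5.4 and 2.3, some finite cover of $X$ is homotopy equivalent to a finite 2-complex. ∎

*Proof of Corollary C.* The universal cover of $X$ is contractible, and $H^3(X;\mathcal A)=0$ for all $\mathcal A$. So $X$ satisfies Wall's condition D(2). By Theorem A it is not homotopy equivalent to a 2-complex.

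Collapse a maximal tree in $X$. Suppose that the result has $r$ cells of dimension 2 and $n$ cells of dimension 3. Let $\mathcal M$ be the relation module of the presentation given by its 2-skeleton. There is an exact sequence
$$0\to\mathbb ZG^n\to\mathbb ZG^r\to\mathcal M\to0.$$
It splits, because $\mathcal M$ is projective when $\operatorname{cd}G=2$. Add $n$ generators that represent the identity. The new presentation has relation module $\mathcal M\oplus\mathbb ZG^n\cong\mathbb ZG^r$.

Suppose that $r$ relators sufficed on these generators, and let $Y$ be the corresponding presentation complex. Then $C_2(\widetilde Y)=\mathbb ZG^r$ maps onto the relation module $\mathbb ZG^r$, with kernel $\pi_2Y$. By Kaplansky's theorem, a surjective endomorphism of a finitely generated free $\mathbb ZG$-module is injective. So $Y$ is aspherical, contradicting Theorem A. ∎

## 8. Proof of Theorem D

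Let $H\le W_L$ be torsion-free of finite index, and let $X_H$ be the quotient of the Davis complex by $H$ [Da]. This is a finite aspherical cube complex with vertex set $H\backslash W_L$. When $H$ is the commutator subgroup, it is the real moment-angle complex studied in [Vy].

At each vertex there is exactly one cube of each *type* $\sigma$, where $\sigma$ is a simplex of $L$. Its vertices form an orbit of the finite group generated by $\sigma$. The cubes are embedded, because $H$ is torsion-free.

Regard $X_H$ as a filled complex. Its 2-complex is the barycentric subdivision of the 2-skeleton, and its pieces are the 3-cubes. At a vertex of the cube complex, the corner loops are the boundaries of the triangles of $L$. Since $H^2(L;\mathbb Z)=0$, the cochain dual to any triangle is a coboundary. So any of the eight vertices of a 3-cube can serve as its pivot. By Lemma 2.2, it suffices to make the pivots distinct.

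Suppose that the triangles of $L$ are partitioned into sets $\mathcal T_1,\dots,\mathcal T_k$. Call an edge *$i$-regular* if it lies in exactly two triangles of $\mathcal T_i\cup\dots\cup\mathcal T_k$, both belonging to $\mathcal T_i$. Suppose that each $\mathcal T_i$ is connected across $i$-regular edges.

Divide the 3-cubes with types in $\mathcal T_i$ into *$i$-blocks*, the classes connected across squares of $i$-regular type. Each vertex of $X_H$ lies in exactly one $i$-block for each $i$.

Order the blocks by $i$. Within a block, start with any cube and continue so that each later cube shares an $i$-regular square with an earlier one. The centre of that square is a free pivot for the later cube. Free pivots are automatically distinct. So only the first cube of each block needs a vertex of $X_H$ as its pivot, and any vertex of the block will do. By Hall's theorem, these vertices can be chosen distinct if every block that needs one has at least $k$ vertices.

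*Part 2.* Let $\mathcal T_i$ consist of the triangles in the $i$th 2-cell. Then $k\le8$, and every block has at least eight vertices.

*Part 1.* Since $H_2(L;\mathbb Q)=0$, the boundaries of any $n\ge1$ triangles are linearly independent 1-cycles. So these triangles involve more than $n$ edges, and some edge lies in exactly one or two of them. Remove those one or two triangles and repeat. This gives a partition in which each $\mathcal T_i$ is of one of two kinds.

- It is a single triangle, with an edge that lies in no later triangle. Each cube of this type has a free pivot at the centre of a square, so these blocks need no vertex.
- It is a pair of triangles $\{a,b,c\}$ and $\{a,b,d\}$ that share an $i$-regular edge.

In the second case $c$ and $d$ are not adjacent, because $L$ is flag and 2-dimensional. So $cd$ has infinite order in $W_L$. By residual finiteness, choose $H$ normal, torsion-free and of finite index, so that each of these elements $cd$ has order at least $k$ in $W_L/H$. The vertex set of a corresponding block is invariant under right multiplication by $c$ and $d$. It therefore has at least $k$ elements. ∎
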